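\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prob}[equation]{Problem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{fact}[equation]{Fact}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}

\begin{document}

\title{Classical integrability does not imply quantum integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 6$ we construct smooth completely integrable systems with $n$ degrees of freedom which have no quantum counterpart. Whatever the star product, two of the integrals cannot be made to commute modulo $\hbar^4$ by adding lower order terms. This gives a negative answer to the existence problem for quantum integrable systems, for both pseudodifferential and Berezin--Toeplitz operators. An example can be obtained from any Lagrangian torus bundle of dimension at least twelve by a modification near one fiber. All fibers remain smooth Lagrangian tori, and only one critical value is created.
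\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We show that a classical integrable system need not be the classical limit of a quantum one. The examples include Lagrangian torus fibrations with a single critical value.

\subsection{Lagrangian fibrations and commuting operators}
We begin with the background. Let $(X^{2n},\omega)$ be a symplectic manifold and let $B$ be an $n$-dimensional manifold.

\begin{defn}
A smooth map $\mu\colon X\to B$ is an {\it integrable system} if the functions in $\mu^*C^\infty(B)$ Poisson commute and $d\mu$ has rank $n$ almost everywhere.
\end{defn}

For $B=\R^n$ this is Liouville integrability. If $\mu$ is a proper submersion with connected fibers, it is a Lagrangian torus bundle.

A {\it star product} \cite{BFFLS} is a unital associative product $f*g=\sum_{m\ge0}\hbar^m\cC_m(f,g)$ on $C^\infty(X;\C)[[\hbar]]$, given by bidifferential operators with $\cC_0(f,g)=fg$ and $\cC_1(f,g)-\cC_1(g,f)=\{f,g\}$. A sequence of adjoint-preserving linear maps $Q^k\colon C_c^\infty(X;\C)\to\mathbb{B}(\mathcal{H}_k)$ is a {\it strict deformation quantization inducing $*$} if $\|Q^k(f)\|\to\|f\|_{C^0}$ and, for all $f,g$ and $m_0$,
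\begin{align}\label{eq_induce}
Q^k(f)Q^k(g)=\sum_{m=0}^{m_0}\Bigl(\frac{-\sqrt{-1}}{k}\Bigr)^mQ^k(\cC_m(f,g))+O(k^{-m_0-1}).
\end{align}

Yamashita \cite[Problem 1.4]{Y} asked for strict deformation quantizations on the Hilbert spaces that geometric quantization attaches to a polarization, and constructed them for prequantized Lagrangian torus bundles. In that case $\mathcal H_k$ is a direct sum over the Bohr--Sommerfeld fibers, and a function on the base acts by a scalar on each summand. As a consequence, $C^\infty(B)$ is a commutative subalgebra for the induced star product \cite[Theorem 4.7]{Y}.

Most integrable systems have singular fibers. A quantization adapted to such a system should still turn the functions on the base into commuting operators. This leads to a classical question.

\begin{prob}\label{prob_main}
Given an integrable system $(f_1,\dots,f_n)$, do there exist commuting semiclassical operators with principal symbols $f_1,\dots,f_n$?
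\end{prob}

The operators are pseudodifferential when $X$ is a cotangent bundle, and Berezin--Toeplitz when $X$ is closed and prequantized. The question is Problem 7.1 in the list of Bolsinov, Matveev, Miranda and Tabachnikov \cite{BMMT}; see also \cite[Section 4]{PV}. The answer is positive for toric systems \cite{CPV}. It is also positive for many individual systems, sometimes only after corrections of order $\hbar^2$ are added \cite{Hi}. Garay and van Straten \cite{GvS} introduced obstruction classes in the holomorphic setting and gave conditions under which they vanish. Another obstruction theory is due to Sharygin and Talalaev \cite{ST}. We know of no earlier example in which every choice of corrections is shown to fail.

Our main theorem provides such examples.

\begin{thm}\label{thm_main}
Let $n\ge6$, let $\mu_0\colon X^{2n}\to B^n$ be an integrable system, and let $x_0$ be a point where $d\mu_0$ has rank $n$. Put $b_0=\mu_0(x_0)$. There exist homeomorphisms $\Psi$ of $X$ and $\varphi$ of $B$, supported in arbitrarily small neighborhoods of $x_0$ and $b_0$, and real functions $h_1,h_2\in C_c^\infty(B)$, with the following properties.
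\begin{enumerate}
\item The map $\Psi$ fixes $\mu_0^{-1}(b_0)$ pointwise and is a symplectomorphism of $X\setminus\{x_0\}$. The map $\varphi$ is smooth, fixes $b_0$, and is a diffeomorphism of $B\setminus\{b_0\}$.
\item The map $\mu:=\varphi\circ\mu_0\circ\Psi^{-1}$ is a smooth integrable system.
\item Put $f_l:=\mu^*h_l$. Let $*$ be any star product on a neighborhood $U$ of $x_0$, and let $g_1,g_2\in C^\infty(U;\C)[[\hbar]]$ satisfy $g_l\equiv f_l$ modulo $\hbar$. Then
\[
g_1*g_2-g_2*g_1\not\equiv0\pmod{\hbar^4}.
\]
\end{enumerate}
If $B=\R^n$, then $h_1,h_2$ can be taken equal to the first two coordinates near $b_0$.
\end{thm}

It follows that Problem \ref{prob_main} has a negative answer on $\C P^n$ and on $T^*\R^n$ for all $n\ge6$ (Corollary \ref{cor_operators}). If $\mu_0$ is a Lagrangian torus bundle, then $\mu$ is topologically the same bundle, and it is a smooth Lagrangian torus bundle over $B\setminus\{b_0\}$. So one critical value is enough to destroy the commutativity obtained in \cite{Y}.

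The power $\hbar^4$ is optimal, since Poisson commuting functions always commute modulo $\hbar^3$ for the Moyal--Weyl product. Our map $\mu$ is flat along its singular fiber. The problem for real analytic systems, and for $2\le n\le5$, is not settled here.

\subsection{A motivation for the construction --- Groenewold's identity}
The commutator of the Moyal--Weyl product on $\R^{2n}$ is
\begin{align}\label{eq_moyal}
f*_{\mathrm{std}}g-g*_{\mathrm{std}}f=\hbar\{f,g\}+\frac{\hbar^3}{24}\cP(f,g)+O(\hbar^5).
\end{align}
Here $\cP(f,g)=\sum\pi^{aa'}\pi^{bb'}\pi^{cc'}\,\del_a\del_b\del_cf\;\del_{a'}\del_{b'}\del_{c'}g$, and $\pi$ is the Poisson tensor. Suppose that $f_1+\hbar^2a_1$ and $f_2+\hbar^2a_2$ commute. On an orbit of the joint flow of $f_1,f_2$, with time coordinates $t_1,t_2$, the form $a_1dt_1+a_2dt_2$ is then a primitive of $-\frac1{24}\cP(f_1,f_2)\,dt_1\wedge dt_2$. So the integral of $\cP(f_1,f_2)$ over a disc in the orbit is determined by the values of $a_1,a_2$ on its boundary.

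We arrange a family of orbits, labelled by $s=(s_1,s_2,s_3)$, for which this integral is $e^{6(s_1+s_2+s_3)}$. At each point of the boundary, the flow has contracted at least two of the three labels by a factor $e^{-r}$. The corrections must therefore have derivatives which are exponentially large in $r$. We use three labels because corrections of order $\hbar$ enter quadratically: any two boundary points then have a contracted label in common.

The main difficulty is to keep the derivatives of $f_1,f_2$ much smaller. Along the boundary, these functions may depend on only one label at a time. We thus need a sequence of flows, each depending on at most one label, whose composition is classically trivial but has a quantum correction depending on all three. Groenewold's identity \cite{Gr} for cubic polynomials gives such a sequence, up to an error vanishing to arbitrarily high order. Cutoff functions make this error harmless.

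The use of a word in which each letter reads one input is reminiscent of Barrington's theorem \cite{Ba}. Conjugation by large diffeomorphisms which commute with the relevant data goes back to Anosov and Katok \cite{AK}. Flat integrals were used by Bolsinov and Taimanov \cite{BT} to construct smooth integrable systems with unexpected properties.

\subsection{Outline of the paper}
Section \ref{sec_prelim} collects three standard facts and a form of Stokes' theorem. In Section \ref{sec_construction} we construct a model on $\R^{2n}$ (Proposition \ref{prop_model}) and insert a sequence of such models into a given integrable system. In Section \ref{sec_star} we treat arbitrary star products and finish the proof of Theorem \ref{thm_main}. We prove a stronger form, in which the corrections need not have an asymptotic expansion. Section \ref{sec_operators} gives the consequences for operators. The estimate of the derivatives of the model is proved in the Appendix.

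\subsection{Notations}
\begin{itemize}
\item For a pair $(q,p)$ of Darboux coordinates, $\{f,g\}=\del_pf\,\del_qg-\del_qf\,\del_pg$.
\item The Hamiltonian vector field of $H$ is $X_H=\{H,\cdot\}$, and $e^{H}$ is its time-one map. A path of diffeomorphisms $\Phi_\tau$ is {\it generated by} $H_\tau$ if $\del_\tau\Phi_\tau=X_{H_\tau}\circ\Phi_\tau$.
\item The index $l$ runs over $\{1,2\}$ and the index $i$ over $\{1,2,3\}$.
\item The polar angle of $t=(t_1,t_2)\in\R^2$ is denoted by $\theta$.
\end{itemize}

\section{Preliminaries}\label{sec_prelim}

\begin{fact}[Carath\'eodory--Jacobi--Lie, see \cite{LM}]\label{fact_CJL}
If $p_1,\dots,p_n$ Poisson commute and have independent differentials at $x_0\in X^{2n}$, they extend to Darboux coordinates $(q,p)$ near $x_0$.
\end{fact}

\begin{fact}[Extension after restriction, \cite{EH}]\label{fact_EH}
On any given compact set, a symplectomorphism of $\R^{2n}$ agrees with a compactly supported Hamiltonian diffeomorphism.
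\end{fact}

\begin{fact}[see \cite{GR}]\label{fact_equiv}
Let $*$ be a star product on an open ball in $\R^{2n}$. There are differential operators $T_m$ such that $T=1+\sum_{m\ge1}\hbar^mT_m$ satisfies $T(f*g)=Tf*_{\mathrm{std}}Tg$.
\end{fact}

The next lemma will control the terms which are quadratic in the corrections.

\begin{lem}\label{lem_stokes}
Let $\Omega\colon E\times E\to E'$ be an antisymmetric bilinear map of finite-dimensional normed spaces. Let $V=V_1dt_1+V_2dt_2$ be a smooth $E$-valued form on $\{|t|\le2\}$. Write $dV=Z\,dt_1\wedge dt_2$, and let $v(\theta)d\theta$ be the restriction of $V$ to the boundary. Then
\[
\int_{|t|\le2}\Omega(V_1,V_2)\,dt=\frac12\iint_{0\le\theta'\le\theta\le2\pi}\Omega(v(\theta'),v(\theta))\,d\theta'd\theta+O(\|V\|_{C^0}\|Z\|_{C^0}),
\]
with a constant depending only on $\Omega$.
\end{lem}

\begin{proof}
In polar coordinates $(\varrho,\theta)$, write $V=V_\varrho d\varrho+V_\theta d\theta$. Put
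\[
W(\varrho,\theta)=\int_0^\theta V_\theta(\varrho,\theta')\,d\theta',\qquad I(\varrho)=\frac12\int_0^{2\pi}\Omega(W,V_\theta)\,d\theta.
\]
We have $\del_\varrho V_\theta=\del_\theta V_\varrho+\varrho Z$. Hence $W(\varrho,2\pi)=O(\|Z\|)$ and $\del_\varrho W=V_\varrho(\varrho,\theta)-V_\varrho(\varrho,0)+O(\|Z\|)$. Up to errors $O(\|V\|\|Z\|)$ we get
\[
I'(\varrho)=\frac12\int\Omega(V_\varrho,V_\theta)\,d\theta+\frac12\int\Omega(W,\del_\theta V_\varrho)\,d\theta=\int\Omega(V_\varrho,V_\theta)\,d\theta,
\]
where the second step is an integration by parts. Now integrate over $0\le\varrho\le2$, using $\Omega(V_\varrho,V_\theta)=\varrho\,\Omega(V_1,V_2)$.
\end{proof}

\section{The construction}\label{sec_construction}

\subsection{A relation among cubic flows}
Let $z=(x,y)$ be Darboux coordinates on $\R^2$. The operator $\cP$ of this plane is
\[
\cP_z(f,g)=f_{yyy}g_{xxx}-3f_{xyy}g_{xxy}+3f_{xxy}g_{xyy}-f_{xxx}g_{yyy}.
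\]
It restricts to an $SL_2(\R)$-invariant antisymmetric form on cubic forms. Groenewold's identity is the following pair of equalities:
\begin{align}\label{eq_groenewold}
\{y^3,x^3\}-3\{xy^2,x^2y\}=0,\qquad \cP_z(y^3,x^3)-3\cP_z(xy^2,x^2y)=72.
\end{align}

Fix $N\ge5$. Let $\fn$ be the space of real power series in $z$ of order at least $3$, modulo those of order at least $N$. It is a nilpotent Lie algebra for the bracket $[f,g]=\{g,f\}$. Let $\exp\fn$ be its simply connected group. With this sign, the product in $\exp\fn$ corresponds to the composition of flows.

\begin{lem}\label{lem_word}
There are nonzero linear forms $\ell_1,\dots,\ell_d$ on $\R^2$ such that
\[
\exp(\lambda\ell_d^3)\cdots\exp(\lambda\ell_1^3)=1\ \text{ in $\exp\fn$ for all $\lambda>0$},\qquad \frac12\sum_{a<b}\cP_z(\ell_a^3,\ell_b^3)=1.
\]
\end{lem}

\begin{proof}
Write $f^{(3)}$ for the cubic part of $f\in\fn$. Brackets have no cubic part, so $\cP_z(g^{(3)},f^{(3)})$ is a $2$-cocycle in $(f,g)$. Let $\hat\fn=\fn\oplus\R$ be the corresponding central extension.

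Cubes of linear forms span the cubic forms. By \eqref{eq_groenewold}, the subalgebra of $\hat\fn$ generated by the elements $(\ell^3,0)$ therefore contains $(0,1)$. By the Chow--Rashevskii theorem, the one-parameter subgroups of these elements generate the connected Lie subgroup of this subalgebra. A real multiple of a cube is a cube, so we can write
\[
\exp(0,1)=\exp(\ell_d^3,0)\cdots\exp(\ell_1^3,0).
\]
Projection to $\fn$ gives the first identity for $\lambda=1$. For general $\lambda$, apply the automorphism of $\fn$ which multiplies terms of degree $m$ by $\lambda^{m-2}$.

The elements $(f,0)$ with $f^{(3)}=0$ form an ideal of $\hat\fn$, and the quotient is two-step nilpotent. The Campbell--Hausdorff formula in this quotient gives the second identity.
\end{proof}

\subsection{A disc of Hamiltonian diffeomorphisms}
Let $M=\R^8$, with Darboux pairs $w_i=(s_i,\sigma_i)$ and $z=(x,y)$. Fix smooth functions $\psi$ and $\chi$ on $\R^2$, supported in the open unit disc, such that near the origin $\psi$ is the first coordinate and $\chi=1$. Put $\psi_i=\psi(w_i)$.

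Let $\fh$ be the space of functions $H(\psi_1,\psi_2,\psi_3,z)$ on $M$, where $H$ is smooth and real, vanishes for $|z|\ge1$, and is $O(|z|^2)$. The flow of such a function preserves each $\psi_i$, moves $z$ by the flow of $H(\psi_1,\psi_2,\psi_3,\cdot)$, and fixes $\{z=0\}$ pointwise. In particular it preserves $\fh$.

We call a smooth connected family of diffeomorphisms of $M$ containing the identity {\it admissible} if its derivative in each parameter is generated by a smooth family of elements of $\fh$. We use two standard formulas.
\begin{itemize}
\item If $\Phi_\tau,\Phi'_\tau$ are generated by $H_\tau,H'_\tau$, then $\Phi_\tau^{-1}\Phi'_\tau$ is generated by $(H'_\tau-H_\tau)\circ\Phi_\tau$.
\item The path $e^{Y_\tau}$ is generated by $\int_0^1(\del_\tau Y_\tau)\circ e^{-\lambda Y_\tau}\,d\lambda$.
\end{itemize}
They show that products and inverses of families of the form $e^{Y}$, $Y\in\fh$, are admissible. All the families below are of this kind.

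Near the origin of $M$, a member of an admissible family has the form
\begin{align}\label{eq_jet}
(s,\sigma,z)\mapsto\bigl(s,\ \sigma+O(|z|^2),\ L\,(z+X_c(z))+O(|z|^3)\bigr).
\end{align}
Here the matrix $L\in SL_2(\R)$ and the cubic form $c$ depend smoothly on $s$ and on the parameters.

\begin{lem}\label{lem_disc}
For each $N\ge5$ there are an admissible family $\Gamma(t)$, $t\in\R^2$, whose derivatives $\del_{t_l}\Gamma$ are generated by $C_l(t)\in\fh$, and finitely many disjoint closed arcs in the circle, each having a type in $\{0,1,2,3,\infty\}$, with the following properties.
\begin{enumerate}
\item For $|t|\ge1$, the map $\Gamma(t)$ depends only on $\theta$, so that $C_1dt_1+C_2dt_2=G_\theta\,d\theta$. The function $G_\theta$ vanishes if $\theta$ lies in no arc. It depends only on $z$ on arcs of type $0$, and only on $(\psi_i,z)$ on arcs of type $i$. It is $O(|z|^N)$ on arcs of type $\infty$.
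\item If $|t|\ge1$ and $\theta$ lies in no arc of type $i$, the entries of $L(t,s)$ are linear combinations of $e^{-s_i},1,e^{s_i}$ with coefficients independent of $s_i$.
\item For $w$ near $0$,
\[
\int_{|t|\le1}\cP_z(C_1,C_2)\big|_{z=0}\,dt=e^{6(s_1+s_2+s_3)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Take $\ell_1,\dots,\ell_d$ from Lemma \ref{lem_word}. Choose quadratic forms $q_a$ with $\{q_a,\ell_a\}=\ell_a$; for instance $q_a=\ell'_a\ell_a$ with $\{\ell'_a,\ell_a\}=1$. The linear vector field $X_{q_a}$ has eigenvalues $\pm1$. Start at the identity and, for $a=1,\dots,d$ in turn, run for unit time each of the seven Hamiltonians
\begin{align}\label{eq_seven}
\psi_1\chi q_a,\ \ \psi_2\chi q_a,\ \ \psi_3\chi q_a,\ \ \chi\ell_a^3,\ \ -\psi_3\chi q_a,\ \ -\psi_2\chi q_a,\ \ -\psi_1\chi q_a,
\end{align}
where $\chi=\chi(z)$. Call the resulting path $\gamma$.

Let $K_a$ be the composition of the first three flows in \eqref{eq_seven}. The composition of all seven is $K_a^{-1}e^{\chi\ell_a^3}K_a=e^{H_a}$, where $H_a=(\chi\ell_a^3)\circ K_a$. Near $z=0$ we have
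\[
H_a=e^{3S}\ell_a^3,\qquad S:=\psi_1+\psi_2+\psi_3.
\]
The path of the seven flows is homotopic with fixed endpoints to $\tau\mapsto e^{\tau H_a}$. Indeed, regard the seven times as independent parameters in a cube, and first run the three flows and their inverses together, keeping the fourth time at zero. So $\gamma$ is homotopic to the path $U_\tau$, $0\le\tau\le1$, which runs $H_1,\dots,H_d$ in turn. Here and below, concatenations are reparametrized so as to be smooth.

Let $H^U_\tau$ generate $U_\tau$. Its Taylor series in $z$ is the right logarithmic derivative of a path $\exp Y_\tau$ in $\exp\fn$ with $Y_0=0$, depending smoothly on $S$. By Lemma \ref{lem_word} we have $Y_1=0$. Regard $Y_\tau$ as a polynomial in $z$, and put
\[
E_\tau=(e^{\chi Y_\tau})^{-1}U_\tau.
\]
The Taylor series of the Hamiltonian generating $e^{\chi Y_\tau}$ is $\int_0^1e^{\lambda\operatorname{ad}Y_\tau}\del_\tau Y_\tau\,d\lambda$ in $\fn$. This is again the right logarithmic derivative of $\exp Y_\tau$. Hence $E_\tau$ is generated by a Hamiltonian which is $O(|z|^N)$. Replacing $Y_\tau$ by $\lambda Y_\tau$, $0\le\lambda\le1$, gives a homotopy with fixed endpoints between $U$ and $E$.

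Thus $\gamma$ followed by the reverse of $E$ is a loop which can be contracted through an admissible family. We parametrize it by $\theta$, with a pause between consecutive pieces, and use the contraction to define $\Gamma$ for $|t|\le1$. The pieces \eqref{eq_seven} have types $1,2,3,0,3,2,1$, and the last piece has type $\infty$. This proves (1).

During the $a$-th block, $L$ is the flow of $q_a$ for the time $\sum_i\tau_is_i$. Here $\tau_i\in[0,1]$, and $\tau_i\in\{0,1\}$ outside the arcs of type $i$. On the last piece $L=1$. This proves (2).

By differentiating \eqref{eq_jet} in $t_l$, we see that the cubic part of $C_l$ at $z=0$ is $(\del_{t_l}c)\circ L^{-1}$. By the invariance of $\cP_z$ and Stokes' theorem, the integral in (3) equals
\[
\int_{|t|\le1}\cP_z(\del_{t_1}c,\del_{t_2}c)\,dt=\frac12\oint_{|t|=1}\cP_z(c,dc).
\]
Along the loop, $c$ changes only on the arcs of type $0$, and on the $a$-th such arc it moves along a segment by $e^{3S}\ell_a^3$. So $c$ traces a closed polygon starting at $0$, and the last integral is $\frac12e^{6S}\sum_{a<b}\cP_z(\ell_a^3,\ell_b^3)=e^{6S}$.
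\end{proof}

\subsection{The model case --- on $\R^{2n}$}\label{subsec_model}
Let $n\ge6$. We write $\R^{2n}=\R^4\times M\times\R^{2n-12}$. The first factor has Darboux pairs $(t_1,p_1),(t_2,p_2)$, and the last has the variable $u$.

\begin{prop}\label{prop_model}
For every integer $j\ge64$ there are a closed ball $\cB\subset\R^{2n}$ centered at $0$ and a constant $K$ such that the following holds. For every sufficiently large $r$ there is a Hamiltonian diffeomorphism $\Psi_r$ supported in $\cB$, such that the functions $F_l:=p_l\circ\Psi_r^{-1}$ have these two properties.
\begin{enumerate}
\item $\|F_l\|_{C^j(\cB)}\le e^{r/200}$.
\item Let $A_1,A_2\in C^\infty(\cB;\C)$ and $\kappa\in\C$. Put
\begin{align}\label{eq_R}
R:=\{F_1+A_1,F_2+A_2\}+\kappa\cP(F_1,F_2),
\end{align}
$\alpha:=\max_l\|A_l\|_{C^{64}(\cB)}$ and $\epsilon:=\|R\|_{C^{64}(\cB)}$. Then
\begin{align}\label{eq_key}
|\kappa|\le K\Bigl(e^{-4r}\alpha+e^{-2r}\alpha^2+\epsilon+e^{2r}\alpha\bigl(\alpha^2+\epsilon+e^{r/100}|\kappa|\bigr)\Bigr).
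\end{align}
\end{enumerate}
\end{prop}

The definition of $\Psi_r$ involves a small number $\delta\in(0,1)$ and a large integer $N$. They depend only on $j$ and are chosen in the Appendix. We put $\rho=e^{-\delta r}$.

Take $\Gamma$ from Lemma \ref{lem_disc} and define
\[
\hat\Gamma(t,p,\mathbf m,u)=\bigl(t,\ p-C(t,\Gamma(t)\mathbf m),\ \Gamma(t)\mathbf m,\ u\bigr),\qquad C=(C_1,C_2),\ \mathbf m\in M.
\]
This is a symplectomorphism. Indeed, $p_l+C_l$ Poisson commutes with the components of $\Gamma(t)^{-1}\mathbf m$, by the definition of $C_l$. By the Jacobi identity, so does $\{p_1+C_1,p_2+C_2\}$. This bracket is a function of $(t,\mathbf m)$, hence of $t$ alone, and it vanishes because it vanishes at $z=0$. So the components of $\hat\Gamma^{-1}$ are Darboux coordinates.

Next we fix the following smooth functions, independently of $r$.
\begin{itemize}
\item A function $h$ on $\R^2$, supported in the open unit disc, with $h(s,\sigma)=-s\sigma$ near $0$. We put $h_\rho(w)=\rho^2h(w/\rho)$.
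\item A function $\zeta\colon\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$.
\item A function $\beta\colon\R\to[0,1]$, supported in $(1,3)$ and equal to $1$ near $2$.
\item Functions $\lambda_1,\lambda_2,\lambda_3$ from the circle to $[0,1]$. We require that $\lambda_i=0$ near the arcs of type $i$, and that {\it at every $\theta$ at least two of the $\lambda_i(\theta)$ equal $1$}.
\item A function $\nu$ from the circle to $[0,1]$, equal to $1$ near the arcs of type $\infty$ and to $0$ near all other arcs.
\end{itemize}
The last two choices are possible because the arcs are disjoint. Define a compactly supported Hamiltonian on $\R^{2n}$ by
\begin{multline}\label{eq_Theta}
\Theta=r\,\beta(|t|)\,\zeta(|p|^2)\,\zeta(|u|^2)\,\zeta(|z|^2)\prod_i\zeta(|w_i|^2)\\
\times\Bigl(1-\nu(\theta)+\nu(\theta)\zeta(|z|^2/\rho^2)\Bigr)\sum_i\lambda_i(\theta)h_\rho(w_i).
\end{multline}
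Let $\Delta$ be the disc on which $|t|\le2$ and all other coordinates vanish. Fix a ball $\cB_0$,  independent of $r$, which contains $\Delta$ and $\operatorname{supp}\Theta$ in its interior. By Fact \ref{fact_EH} there is a compactly supported Hamiltonian diffeomorphism $\tilde\Gamma$ which agrees with $\hat\Gamma$ on $\cB_0\cup\hat\Gamma^{-1}(\cB_0)$. We set
\[
\Psi_r:=e^{\Theta}\circ\tilde\Gamma,
\]
and take for $\cB$ a ball containing $\cB_0$ and the support of $\tilde\Gamma$. On $\cB_0$ we have
\begin{align}\label{eq_F}
F_l=(p_l+C_l)\circ e^{-\Theta}.
\end{align}

\begin{proof}[Proof of Proposition \ref{prop_model}]
Property (1) is proved in the Appendix. Here we deduce (2). The implied constants may depend on $j$, but not on $r$, $A_l$ or $\kappa$.

{\it Step 1: the map $\Psi_r$ near $\Delta$.}
Put $r_i(t)=r\beta(|t|)\lambda_i(\theta)\in[0,r]$. Near $\Delta$ we have $\Theta=-\sum_ir_i(t)s_i\sigma_i$. Together with \eqref{eq_jet}, this gives
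\begin{multline}\label{eq_Psi}
\Psi_r(t,p,s,\sigma,z,u)\\
=\Bigl(t,\ p+\sum_is_i\sigma_i\nabla r_i,\ (e^{-r_i}s_i)_i,\ (e^{r_i}\sigma_i)_i,\ L(t,s)z,\ u\Bigr)+O(|z|^2)
\end{multline}
near $\Delta$. The neighborhood depends on $r$, which does not matter because we only use derivatives at points of $\Delta$.

For a function $b$, let $\bar b(t,s)$ be its restriction to $p=\sigma=z=u=0$. Let $|b|_\Delta$ be the maximum of the derivatives $\del_s^\gamma\bar b(t,0)$ over $|\gamma|\le60$ and $|t|\le2$. Let $b=A\circ\Psi_r$, and let $\nabla$ be the gradient in all $2n$ variables. By \eqref{eq_Psi},
\begin{align}\label{eq_chain}
\bar b(t,s)=\bar A\bigl(t,(e^{-r_i}s_i)_i\bigr),\qquad \overline{\nabla b}(t,s)=J(t,s)\,\overline{\nabla A}\bigl(t,(e^{-r_i}s_i)_i\bigr).
\end{align}
The nonzero entries of the matrix $J$ are $1$, $e^{\pm r_i}$, $s_i\del_{t_l}r_i$, $-e^{-r_i}s_i\del_{t_l}r_i$, and the entries of $L(t,s)$. In particular,
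\begin{align}\label{eq_size}
|b|_\Delta=O(\|A\|_{C^{60}}),\qquad|\nabla b|_\Delta=O(e^r\|A\|_{C^{61}}).
\end{align}

Suppose that $|t|=2$ and $\lambda_i(\theta)=1$. Then $r_i(t)=r$, and $\nabla r_i(t)=0$ because this is a maximum. Moreover $\theta$ lies in no arc of type $i$. By \eqref{eq_chain} and Lemma \ref{lem_disc}(2), the function $\bar b$ and each component of $\overline{\nabla b}$ have the form
\begin{align}\label{eq_slow}
\sum_{m=-1}^{1}e^{ms_i}\phi_m(e^{-r}s_i,\hat s),
\end{align}
where $\hat s$ stands for the other two variables. The derivatives of $\phi_m$ at $0$ up to order $60$ obey the corresponding bound in \eqref{eq_size}.

{\it Step 2: a test functional.}
Consider the operator of order $60$
\[
D=\prod_{i=1}^3\prod_{m=-2}^{2}(\del_{s_i}-m)^4,\qquad\text{and put}\qquad\langle b\rangle:=\int_{|t|\le2}(D\bar b)(t,0)\,dt.
\]
For $|m|\le2$ we have
\begin{align}\label{eq_gain}
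(\del_{s_i}-m)^4\bigl(e^{ms_i}\phi(e^{-r}s_i,\hat s)\bigr)=e^{-4r}e^{ms_i}(\del_1^4\phi)(e^{-r}s_i,\hat s).
\end{align}
So applying $D$ to such a function gains a factor $e^{-4r}$.

Put $b_l=A_l\circ\Psi_r$. Since $F_l\circ\Psi_r=p_l$ and $\Psi_r$ is symplectic, \eqref{eq_R} becomes
\begin{align}\label{eq_straight}
\del_{t_1}b_2-\del_{t_2}b_1+\{b_1,b_2\}+\kappa\,\cP(F_1,F_2)\circ\Psi_r=R\circ\Psi_r.
\end{align}
We apply $\langle\cdot\rangle$ to each term. The right hand side gives $O(\epsilon)$ by \eqref{eq_size}.

{\it Step 3: the term with $\cP$.}
Near $\Delta$, formula \eqref{eq_F} reads
\[
F_l=p_l-\sum_i(\del_{t_l}r_i)s_i\sigma_i+C_l\bigl(t,(e^{r_i}s_i)_i,z\bigr).
\]
Every third derivative of $F_l$ involving $p$ or $u$ vanishes. So in $\cP(F_1,F_2)$ only derivatives along $M$ contribute. The middle term is quadratic on $M$ and $C_l$ does not depend on $\sigma$, so only $\cP_z(C_1,C_2)$ remains.

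For $|t|\ge1$ this vanishes, because $C_1$ and $C_2$ are proportional at fixed $t$. For $|t|\le1$ we have $r_i=0$. By Lemma \ref{lem_disc}(3),
\begin{align}\label{eq_anomaly}
\langle\cP(F_1,F_2)\circ\Psi_r\rangle=De^{6(s_1+s_2+s_3)}\big|_{s=0}=(4\cdot5\cdot6\cdot7\cdot8)^{12}\neq0.
\end{align}

{\it Step 4: the linear term.}
By Stokes' theorem, \eqref{eq_slow} and \eqref{eq_gain},
\begin{align}\label{eq_linear}
\langle\del_{t_1}b_2-\del_{t_2}b_1\rangle=\oint_{|t|=2}\sum_l(D\bar b_l)(t,0)\,dt_l=O(e^{-4r}\alpha).
\end{align}

{\it Step 5: the quadratic term.}
Let $E$ be the space of $60$-jets at $s=0$ of $\C^{2n}$-valued functions of $s$. Define $\Omega\colon E\times E\to\C$ by $\Omega(v,v')=D(\pi(v,v'))|_{s=0}$, where $\pi$ is the constant Poisson tensor. Let $V_l(t)\in E$ be the jet of $\overline{\nabla b_l}(t,\cdot)$. Then
\[
\langle\{b_1,b_2\}\rangle=\int_{|t|\le2}\Omega(V_1,V_2)\,dt,
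\]
and $\|V\|_{C^0}=O(e^r\alpha)$ by \eqref{eq_size}.

By \eqref{eq_straight}, $Z=\del_{t_1}V_2-\del_{t_2}V_1$ is the jet of the restriction of
\[
\nabla\Bigl(\bigl(R-\{A_1,A_2\}-\kappa\cP(F_1,F_2)\bigr)\circ\Psi_r\Bigr).
\]
So \eqref{eq_size} and property (1) give $\|Z\|_{C^0}=O\bigl(e^r(\alpha^2+\epsilon+e^{r/100}|\kappa|)\bigr)$.

We apply Lemma \ref{lem_stokes}. Given $\theta$ and $\theta'$, there is an $i$ with $\lambda_i(\theta)=\lambda_i(\theta')=1$, since any two $2$-element subsets of $\{1,2,3\}$ meet. For this $i$, both $v(\theta)$ and $v(\theta')$ have the form \eqref{eq_slow}. Hence $\pi(v(\theta'),v(\theta))$ is a sum of terms $e^{ms_i}\phi(e^{-r}s_i,\hat s)$ with $|m|\le2$, where the $60$-jet of $\phi$ is $O(e^{2r}\alpha^2)$. By \eqref{eq_gain} we get $\Omega(v(\theta'),v(\theta))=O(e^{-2r}\alpha^2)$. Therefore
\begin{align}\label{eq_quadratic}
\langle\{b_1,b_2\}\rangle=O\Bigl(e^{-2r}\alpha^2+e^{2r}\alpha\bigl(\alpha^2+\epsilon+e^{r/100}|\kappa|\bigr)\Bigr).
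\end{align}
Inserting \eqref{eq_anomaly}, \eqref{eq_linear} and \eqref{eq_quadratic} in \eqref{eq_straight} proves \eqref{eq_key}.
\end{proof}

\subsection{The general case}\label{subsec_general}
Let $\mu_0$ and $x_0$ be as in Theorem \ref{thm_main}. Choose coordinates $b=(b',b'')\in\R^2\times\R^{n-2}$ on $B$ centered at $b_0$. Let $h_1,h_2\in C_c^\infty(B)$ equal the first two coordinates near $b_0$. By Fact \ref{fact_CJL} there are Darboux coordinates centered at $x_0$ in which $\mu_0$ is the vector of the $n$ momenta. We name these coordinates as in subsection \ref{subsec_model}, so that the first two components of $\mu_0$ are $p_1$ and $p_2$.

Fix a large integer $j_0\ge64$. For $j\ge j_0$, let $\cB_j$ and $K_j$ be given by Proposition \ref{prop_model}. Let $x_j$ be the point with $p_1=4^{-j}$ and all other coordinates zero. Choose $\eta_j\in(0,1)$ such that the ball $\cB'_j:=x_j+\eta_j\cB_j$ has radius at most $4^{-j-1}$. On $\cB'_j$, the function $|\mu_0|$ takes values in
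\[
I_j:=[3\cdot4^{-j-1},\,5\cdot4^{-j-1}].
\]
These intervals are pairwise disjoint.

We now choose numbers $r^{(j)}$ tending to infinity so fast that all the conditions below hold. Put
\[
\varepsilon_j=e^{-r^{(j)}/100},\qquad k_j=e^{3r^{(j)}}.
\]
We require that $k_j$ is an integer and that
\begin{align}\label{eq_choice}
K_j\le\varepsilon_j^{-1},\qquad\eta_j^{-4}\le\varepsilon_j^{-1}.
\end{align}
After $r^{(j)}$, we choose a much smaller number $\varepsilon_j'>0$.

Define $\Psi(x_j+\eta_j\xi)=x_j+\eta_j\Psi_{r^{(j)}}(\xi)$ on $\cB'_j$, and let $\Psi$ be the identity elsewhere. The balls shrink to $x_0$ and do not meet $\mu_0^{-1}(b_0)$. So $\Psi$ is a homeomorphism with the properties in Theorem \ref{thm_main}(1).

Fix nondecreasing smooth functions $\vartheta_j\colon\R\to[0,1]$, for $j\ge j_0-1$, which are $0$ near $I_{j+1}$ and $1$ from $\min I_j$ on. With $\varepsilon_{j_0-1}=\varepsilon'_{j_0-1}=1$, put
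\[
\phi'=\sum_j(\varepsilon_j-\varepsilon_{j+1})\vartheta_j,\qquad\phi''=\sum_j(\varepsilon'_j-\varepsilon'_{j+1})\vartheta_j,
\]
and
\[
\varphi(b',b'')=\bigl(\phi'(|b|)\,b',\ \phi''(|b|)\,b''\bigr).
\]
If the two sequences decrease fast enough, $\varphi$ is smooth and flat at $0$. It is the identity for $|b|\ge4^{1-j_0}$. The functions $\phi',\phi''$ are positive and nondecreasing on $(0,\infty)$. So $\varphi$ maps the concentric spheres linearly onto concentric ellipsoids whose semi-axes grow with positive speed. Hence it is a homeomorphism, and a diffeomorphism away from $0$. For $|b|\in I_j$ we have $\varphi(b)=(\varepsilon_jb',\varepsilon_j'b'')$.

Put $\mu=\varphi\circ\mu_0\circ\Psi^{-1}$ and $f_l=\mu^*h_l$. Writing $F_l$ for the functions of the $j$-th model, we have
\begin{align}\label{eq_f}
f_l(x_j+\eta_j\xi)=\text{constant}+\varepsilon_j\eta_jF_l(\xi),\qquad\xi\in\cB_j.
\end{align}
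The difference $\mu-\varphi\circ\mu_0$ is a sum of smooth maps supported in the balls $\cB_j'$. By Proposition \ref{prop_model}(1), the first two components of the $j$-th summand have $C^j$-norm at most $c_je^{-r^{(j)}/200}$, with $c_j$ independent of $r^{(j)}$. The other components carry the factor $\varepsilon_j'$. So we can make the $C^j$-norm of the $j$-th summand at most $2^{-j}$, and then $\mu$ is smooth.

The functions in $\mu^*C^\infty(B)$ Poisson commute on $X\setminus\{x_0\}$, hence everywhere. The set $\mu_0^{-1}(b_0)$ has measure zero, and outside it $\mu$ differs from $\mu_0$ by diffeomorphisms. So $\mu$ is an integrable system. This proves (1) and (2) of Theorem \ref{thm_main}. The supports of $\Psi$ and $\varphi$ are as small as we like if $j_0$ is large.

\begin{prop}\label{prop_nogo}
Let $U$ be a neighborhood of $x_0$ in the Darboux chart. There are no sequences $g_1^k,g_2^k\in C^\infty(U;\C)$ such that, as $k\to\infty$,
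\[
\|g^k_l-f_l\|_{C^{64}(U)}=O(k^{-1}),\qquad\Bigl\|\{g_1^k,g_2^k\}-\frac1{24k^2}\cP(f_1,f_2)\Bigr\|_{C^{64}(U)}=O(k^{-5/2}).
\]
\end{prop}

\begin{proof}
Suppose that such sequences exist. Take $j$ so large that $\cB_j'\subset U$, and write $r=r^{(j)}$ and $k=k_j=e^{3r}$. On $\cB_j$ put
\[
A_l(\xi)=\frac{(g_l^k-f_l)(x_j+\eta_j\xi)}{\varepsilon_j\eta_j},\qquad\kappa=-\frac1{24k^2\eta_j^4}.
\]
By \eqref{eq_f}, the function $R$ in \eqref{eq_R} is
\[
R(\xi)=\varepsilon_j^{-2}\Bigl(\{g_1^k,g_2^k\}-\frac1{24k^2}\cP(f_1,f_2)\Bigr)(x_j+\eta_j\xi).
\]
The hypotheses and \eqref{eq_choice} give, with constants independent of $j$,
\[
\alpha=O(e^{-2.98r}),\qquad\epsilon=O(e^{-7.48r}),\qquad\tfrac1{24}e^{-6r}\le|\kappa|\le e^{-5.99r}.
\]
The four terms inside the parentheses in \eqref{eq_key} are then
\[
O(e^{-6.98r}),\qquad O(e^{-7.96r}),\qquad O(e^{-7.48r}),\qquad O(e^{-6.94r}).
\]
Since $K_j\le e^{r/100}$, we obtain $e^{-6r}=O(e^{-6.93r})$. This is false for large $j$.
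\end{proof}

\section{Star products}\label{sec_star}
We now pass from the Moyal--Weyl product to an arbitrary one. The system $\mu$ is the one just constructed; it does not depend on the star product.

\begin{thm}\label{thm_bounded}
Let $*$ be a star product on a neighborhood $U$ of $x_0$, with coefficients $\cC_m$. Let $g_1^k,g_2^k$ be sequences such that $k(g_l^k-f_l)$ is bounded in $C^\infty(U;\C)$. Then the sequence
\[
c^k:=\sum_{m=1}^3\Bigl(\frac{-\sqrt{-1}}{k}\Bigr)^m\bigl(\cC_m(g_1^k,g_2^k)-\cC_m(g_2^k,g_1^k)\bigr)
\]
is not $O(k^{-4})$ uniformly on any neighborhood of $x_0$.
\end{thm}

\begin{proof}
Suppose that it is. We may shrink $U$ to a ball in the Darboux chart. Since $c^k$ is bounded in $C^\infty$, the interpolation inequalities show that $c^k=O(k^{-7/2})$ in $C^\infty$ on a smaller ball.

Take $T$ from Fact \ref{fact_equiv}. Put $\hbar=-\sqrt{-1}/k$ and
\[
T^k=1+\hbar T_1+\hbar^2T_2+\hbar^3T_3,\qquad\tilde g_l^k=T^kg_l^k.
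\]
Then $\tilde g_l^k=f_l+O(k^{-1})$ in $C^\infty$. The identity $T(f*g)=Tf*_{\mathrm{std}}Tg$ is, in each order, an identity of bidifferential operators. So \eqref{eq_moyal} gives
\[
\hbar\{\tilde g_1^k,\tilde g_2^k\}+\frac{\hbar^3}{24}\cP(\tilde g_1^k,\tilde g_2^k)=T^kc^k+O(k^{-4})=O(k^{-7/2})
\]
in $C^\infty$. Divide by $\hbar$, and use $\cP(\tilde g_1^k,\tilde g_2^k)=\cP(f_1,f_2)+O(k^{-1})$. The result contradicts Proposition \ref{prop_nogo}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Parts (1) and (2) were proved in subsection \ref{subsec_general}. Suppose that $g_1,g_2$ violate (3). Truncate these series after the term in $\hbar^3$ and substitute $\hbar=-\sqrt{-1}/k$. The resulting sequences have $c^k=O(k^{-4})$ near $x_0$, which contradicts Theorem \ref{thm_bounded}.
\end{proof}

\section{The relation with Berezin--Toeplitz and pseudodifferential operators}\label{sec_operators}
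In this section $\mu$ is constructed from a proper integrable system $\mu_0$ with $n\ge6$. Then $f_1$ and $f_2$ have compact support.

\begin{thm}\label{thm_strict}
Let $\{Q^k\}_k$ be any strict deformation quantization of $X$ inducing a star product. Suppose that
\[
P_l^k=Q^k\bigl(f_l+k^{-1}f_{l,1}+k^{-2}f_{l,2}+k^{-3}f_{l,3}\bigr)+O(k^{-4})
\]
with $f_{l,m}\in C_c^\infty(X;\C)$. Then $\liminf_{k\to\infty}k^3\|[P_1^k,P_2^k]\|>0$.
\end{thm}

\begin{proof}
By \eqref{eq_induce} we have $[P_1^k,P_2^k]=\sum_{m=1}^3(-\sqrt{-1}/k)^mQ^k(c_m)+O(k^{-4})$, where the $c_m$ are the coefficients of the star commutator of the two symbols. By Theorem \ref{thm_main}, some $c_m$ is nonzero. Apply $\|Q^k(c_m)\|\to\|c_m\|_{C^0}$ to the first such $m$.
\end{proof}

\begin{cor}\label{cor_operators}
Let $n\ge6$.
\begin{enumerate}
\item Let $X^{2n}$ be a closed prequantized symplectic manifold carrying an integrable system $X\to\R^n$, for example $\C P^n$. Then $X$ carries an integrable system whose components are not the principal symbols of commuting Berezin--Toeplitz operators. The system does not depend on the almost complex structure or on the auxiliary line bundle.
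\item On $T^*\R^n$ there is an integrable system, equal to that of $n$ harmonic oscillators outside a compact set, whose components are not the principal symbols of commuting semiclassical pseudodifferential operators.
\end{enumerate}
\end{cor}

\begin{proof}
Berezin--Toeplitz quantization is a strict deformation quantization inducing a star product, and every Berezin--Toeplitz operator has an expansion as in Theorem \ref{thm_strict}. In the generality needed here this is proved in \cite[Section 1]{Ch}; the sign convention for $\hbar$ plays no role. This gives (1).

For (2), let $\mu_0$ be the system of harmonic oscillators. If two pseudodifferential operators commute, the Weyl symbol of their commutator vanishes. By the composition formula \cite[Chapter 4]{Z}, this symbol is $c^k+O(k^{-4})$ near $x_0$, where $c^k$ is formed with the Moyal--Weyl product and $1/k$ is the semiclassical parameter. This contradicts Theorem \ref{thm_bounded}.
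\end{proof}

In (2), the lower order parts of the symbols need not have an asymptotic expansion.

We return to the question of \cite{Y}. Let $\mu_0$ be a Lagrangian torus bundle on a prequantized manifold. Each fiber of $\mu_0$ meets at most one of the balls $\cB'_j$. So each fiber of $\mu$ is the image of a fiber of $\mu_0$ under a Hamiltonian diffeomorphism. The Bohr--Sommerfeld fibers of the two maps therefore correspond, and $\mu$ has perfectly well-defined Bohr--Sommerfeld Hilbert spaces. Nevertheless, the construction of \cite{Y} has no analogue for $\mu$.

\begin{cor}
There is no strict deformation quantization inducing a star product for which all the operators $Q^k(\mu^*h)$, $h\in C_c^\infty(B)$, commute. In particular there is none in which they act by scalars on the summands of a decomposition of $\mathcal H_k$, whatever multiplicities are assigned to the fibers.
\end{cor}

\begin{proof}
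Apply Theorem \ref{thm_strict} with all $f_{l,m}=0$.
\end{proof}

\begin{rem}
It is essential that the corrections have symbols. On a closed manifold, the Toeplitz operators of two Poisson commuting real functions have a commutator of norm $O(k^{-2})$. By the theorem of Kachkovskiy and Safarov \cite{KS}, they are within $O(k^{-1})$ of commuting Hermitian matrices. For our $f_1,f_2$, these matrices cannot be chosen to be Berezin--Toeplitz operators.
\end{rem}

\section{Appendix}

\subsection{A proof of Proposition \ref{prop_model}(1)}
Fix $j$. We call an $r$-dependent function {\it moderate} on a set if its derivatives up to order $j$ are $O((r/\rho)^c)$ there, with an exponent $c$ depending only on $j$. The implied constant may depend on $N$ and $\delta$. Sums and products of moderate functions are moderate. So is the composition of a fixed smooth function with bounded moderate functions.

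\begin{proof}[Proof of Proposition \ref{prop_model}(1)]
We first describe the flow of $\Theta$. The eight functions
\begin{align}\label{eq_eight}
h_\rho(w_i),\qquad\zeta(|w_i|^2),\qquad|z|^2,\qquad|u|^2
\end{align}
are moderate. They Poisson commute with each other, because $\zeta(|w_i|^2)=1$ near the support of $h_\rho(w_i)$. They also commute with $t$ and $p$. By \eqref{eq_Theta}, $\Theta$ is a function of $(t,p)$ and of these eight functions, so all eight are conserved.

The coordinates $(t,p)$ therefore follow a Hamiltonian flow with parameters. Since $h_\rho=O(\rho^2)$, the derivatives of $\Theta$ with respect to $(t,p)$ are $O(r\rho^2)$, which tends to $0$. Hence, for times in $[-1,1]$, the coordinates $(t,p)$ move by $o(1)$. By Gronwall's inequality they are moderate functions of the initial point.

The other coordinates move by the commuting flows of the functions \eqref{eq_eight}. The time for each is the integral, along the trajectory, of the corresponding partial derivative of $\Theta$. These times are moderate, and the time for $h_\rho(w_i)$ is at most $r$ in absolute value. The flow of $h_\rho$ is a rescaling of the flow of $h$, so its derivatives up to order $j$ are at most exponential in $r$. The other five flows are rotations. Since $\delta<1$, we conclude that
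\begin{align}\label{eq_crude}
\|e^{-\Theta}\|_{C^j(\cB)}=O(e^{c'r}),
\end{align}
where $c'\ge0$ depends only on $j$.

Outside $\operatorname{supp}\Theta$, the function $F_l$ equals $p_l\circ\tilde\Gamma^{-1}$, which does not depend on $r$. On $\operatorname{supp}\Theta$ we use \eqref{eq_F}. The term $p_l\circ e^{-\Theta}$ is moderate. The other term is
\[
C_l\circ e^{-\Theta}=\bigl((\del_{t_l}\theta)\,G_\theta\bigr)\circ e^{-\Theta},
\]
because $|t|>1$ there. Let $\xi\in\operatorname{supp}\Theta$, and let $\theta'$ be the angle of $e^{-\Theta}(\xi)$. If $\theta'$ lies in no arc, this term vanishes near $\xi$. Otherwise, for large $r$, the angle stays close to that arc along the trajectories of all points near $\xi$. There are three cases.

{\it Type $0$.} Here $\nu=0$, so $\Theta$ depends on $z$ only through $\zeta(|z|^2)$. The flow fixes $z$ if $|z|\le1$, and preserves $|z|$ otherwise. Since $G$ depends only on $(\theta,z)$ and vanishes for $|z|\ge1$, the term is a fixed smooth function of $t\circ e^{-\Theta}$ and $z$. So it is moderate.

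{\it Type $i$.} The same holds for $z$. In addition $\lambda_i=0$, so $\Theta$ depends on $w_i$ only through $\zeta(|w_i|^2)$, and the flow preserves $\psi_i$. Since $G$ depends only on $(\theta,\psi_i,z)$, the term is again moderate.

{\it Type $\infty$.} Here $\nu=1$. If $|z|>2\rho$, then $e^{-\Theta}$ is the identity near $\xi$, and the term does not depend on $r$. If $|z|\le2\rho$, recall that the flow preserves $|z|$ and that $G=O(|z|^N)$. The derivatives of $C_l$ up to order $j$ are thus $O(\rho^{N-j})$ at $e^{-\Theta}(\xi)$. By \eqref{eq_crude} and the chain rule, the derivatives of the term are $O(\rho^{N-j}e^{jc'r})$.

Altogether,
\[
\|F_l\|_{C^j(\cB)}=O\bigl(r^ce^{c\delta r}+e^{(jc'-(N-j)\delta)r}\bigr),
\]
where $c$ and $c'$ depend only on $j$. Choose $\delta$ with $c\delta\le1/400$, and then $N>j$ with $(N-j)\delta\ge jc'$. The right hand side is then at most $e^{r/200}$ for all large $r$.
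\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, {\it Trans. Moscow Math. Soc.} 23 (1970), 1--35.

\bibitem{Ba} D. A. Barrington, Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$, {\it J. Comput. System Sci.} 38 (1989), 150--164.

\bibitem{BFFLS} F. Bayen, M. Flato, C. Fronsdal, A. Lichnerowicz and D. Sternheimer, Deformation theory and quantization I, {\it Ann. Physics} 111 (1978), 61--110.

\bibitem{BMMT} A. Bolsinov, V. Matveev, E. Miranda and S. Tabachnikov, Open problems, questions, and challenges in finite-dimensional integrable systems, {\it Philos. Trans. Roy. Soc. A} 376 (2018); arXiv:1804.03737.

\bibitem{BT} A. V. Bolsinov and I. A. Taimanov, Integrable geodesic flows with positive topological entropy, {\it Invent. Math.} 140 (2000), 639--650.

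\bibitem{Ch} L. Charles, Quantization of compact symplectic manifolds, {\it J. Geom. Anal.} 26 (2016), 2664--2710; arXiv:1409.8507.

\bibitem{CPV} L. Charles, \'A. Pelayo and S. V\~u Ng\d{o}c, Isospectrality for quantum toric integrable systems, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013), 815--849.

\bibitem{EH} I. Ekeland and H. Hofer, Symplectic topology and Hamiltonian dynamics, {\it Math. Z.} 200 (1989), 355--378.

\bibitem{GvS} M. Garay and D. van Straten, Classical and quantum integrability, {\it Mosc. Math. J.} 10 (2010), 519--545.

\bibitem{Gr} H. J. Groenewold, On the principles of elementary quantum mechanics, {\it Physica} 12 (1946), 405--460.

\bibitem{GR} S. Gutt and J. Rawnsley, Equivalence of star products on a symplectic manifold: an introduction to Deligne's \v{C}ech cohomology classes, {\it J. Geom. Phys.} 29 (1999), 347--392.

\bibitem{Hi} J. Hietarinta, Classical versus quantum integrability, {\it J. Math. Phys.} 25 (1984), 1833--1840.

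\bibitem{KS} I. Kachkovskiy and Yu. Safarov, Distance to normal elements in $C^*$-algebras of real rank zero, {\it J. Amer. Math. Soc.} 29 (2016), 61--80.

\bibitem{LM} P. Libermann and C.-M. Marle, {\it Symplectic Geometry and Analytical Mechanics}, Reidel, 1987.

\bibitem{PV} \'A. Pelayo and S. V\~u Ng\d{o}c, Hamiltonian dynamics and spectral theory for spin-oscillators, {\it Comm. Math. Phys.} 309 (2012), 123--154; arXiv:1005.0439.

\bibitem{ST} G. Sharygin and D. Talalaev, Deformation quantization of integrable systems, {\it J. Noncommut. Geom.} 11 (2017), 741--756.

\bibitem{Y} M. Yamashita, A new construction of strict deformation quantization for Lagrangian fiber bundles, arXiv preprint, 2020.

\bibitem{Z} M. Zworski, {\it Semiclassical Analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
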